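\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\bdry}{\partial_\infty}
\newcommand{\e}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\AC}{AC}
\DeclareMathOperator{\dvg}{div}

\begin{document}

\title[M\"obius actions and $C^2$ horospherical distributions]{Rigidity for M\"obius actions on fractal spheres and for $C^2$ horospherical distributions}
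\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
M. Bonk and B. Kleiner, and later K. Kinneberg, recognized the boundary of real hyperbolic space among metric spaces with an expanding quasi-M\"obius action, using sharp conditions on dimension and length. We prove a rigidity theorem for M\"obius actions that recognizes the boundaries of all rank one symmetric spaces. It assumes nothing about dimension or length, only that the metric is twice differentiable in each variable and non-degenerate off the diagonal. As a consequence, a closed negatively curved manifold whose horospherical distribution is of class $C^2$ is locally symmetric. This settles a long-standing problem, in every dimension and with no pinching assumption.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian manifold of negative sectional curvature. The basic examples are the locally symmetric ones, which are covered by a hyperbolic space over the reals, the complex numbers, the quaternions or the octonions. In dimension at least three, a manifold carries at most one such metric up to scale, by Mostow's theorem \cite{Mos73}. It may carry none, as the examples of Mostow--Siu \cite{MS80} and Gromov--Thurston \cite{GT87} show. A central problem is therefore to find properties that force $M$ to be locally symmetric.

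The sphere at infinity of the universal cover is a natural place to look. It has a metric, fractal in general, for which $\pi_1(M)$ acts by M\"obius maps. Two kinds of criteria have been studied: one asks that this sphere be as small as possible, and the other that it be smooth. Our goal is a criterion of the second kind with the optimal number of derivatives.

\subsection{Small boundaries}

Suppose that $M$ admits a locally symmetric metric and $\dim M\geq 3$. U. Hamenst\"adt \cite{Ham90} showed that, among metrics with maximal curvature $-1$, the symmetric one is the only one that minimizes the Hausdorff dimension of the boundary. M. Bourdon \cite{Bou96} extended this to actions on $\CAT(-1)$-spaces. Both theorems need the symmetric model in advance. M. Bonk and B. Kleiner \cite{BK02} removed this requirement in the real hyperbolic case, by comparing the Hausdorff dimension with the topological dimension. K. Kinneberg carried their theorem over to fractal spheres.

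\begin{theorem}[Kinneberg \cite{Kin15}]\label{kinneberg}
Let $n\geq 2$ and $0<\e\leq 1$. Let $(Z,d)$ be an Ahlfors $n/\e$-regular metric $n$-sphere in which a $\delta$-chain from $x$ to $y$ always has at least $c(d(x,y)/\delta)^{1/\e}$ steps. If a group acts on $Z$ cocompactly on triples, distorting cross-ratios by a bounded factor, then a bi-Lipschitz map onto $(\Sp^n,|\cdot|^\e)$ conjugates the action to a M\"obius action.
\end{theorem}

One motivation for this work was Cannon's conjecture, of which a proof has recently been announced \cite{OAI26}. In higher dimensions, the examples above show that some hypothesis beyond topology is needed. A comparison with the topological dimension, however, can only detect real hyperbolic space.

\subsection{Smooth boundaries}

The horospheres of $\tilde M$ define the strong stable and strong unstable distributions of the geodesic flow on the unit tangent bundle of $M$. The map $v\mapsto -v$ exchanges the two, so they have the same regularity, and we refer to either as the \emph{horospherical distribution}. It is always H\"older continuous, and it is real analytic when $M$ is locally symmetric.

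For surfaces, E. Ghys \cite{Ghy87} and S. Hurder and A. Katok \cite{HK90} proved that a $C^2$ horospherical distribution forces constant curvature. The exponent is optimal, since on a surface this distribution is always $C^{1,\alpha}$ for every $\alpha<1$ \cite{HK90}. In higher dimensions, work of M. Kanai \cite{Kan88} and of R. Feres and A. Katok \cite{FK89} under pinching assumptions led to the following result.

\begin{theorem}[Benoist--Foulon--Labourie \cite{BFL92}, Besson--Courtois--Gallot \cite{BCG95}]\label{bfl}
A closed negatively curved manifold whose horospherical distribution is of class $C^\infty$ is locally symmetric.
\end{theorem}

The proof in \cite{BFL92} rests on Gromov's open-dense orbit theorem \cite{Gro88}, and the number of derivatives it uses grows with the dimension. B. Hasselblatt \cite{Has92} showed that a number of derivatives depending on the pinching also suffices. It has long been expected that two derivatives are always enough; see the survey \cite{Has02}. Hamenst\"adt \cite{Ham95} proved that if the distribution is $C^2$, then the Liouville measure has maximal entropy. The expected statement would thus follow from Katok's entropy conjecture, but to our knowledge both have remained open.

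\subsection{Rigidity with two derivatives}

Our main theorem concerns metric spaces. We call a metric $d$ on a $C^2$ manifold \emph{non-degenerate of class $C^{2,2}$} if, off the diagonal, $\log d(\xi,x)$ can be differentiated twice in each variable and its mixed Hessian is invertible (see Definition \ref{c22}).

\begin{theorem}\label{main}
Let $Z$ be a closed connected $C^2$ manifold of dimension $n\geq 1$, and let $d$ be a metric on $Z$ that is non-degenerate of class $C^{2,2}$. Suppose that a group $\Gamma$ acts on $(Z,d)$ by M\"obius homeomorphisms, properly discontinuously and cocompactly on triples.

Then there are a rank one symmetric space $S$ of non-compact type, a homeomorphism $f\colon Z\to\bdry S$, a number $0<\e\leq 1$, and a continuous function $\varphi\colon Z\to(0,\infty)$ such that
$$d(x,y)=\varphi(x)\varphi(y)\,\rho(f(x),f(y))^{\e}\qquad\text{for all }x,y\in Z,$$
where $\rho$ is the Bourdon metric on $\bdry S$. The map $f$ conjugates the action of $\Gamma$ to the boundary extension of a geometric action on $S$.
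\end{theorem}

\begin{remark}
As in Theorem \ref{kinneberg}, the conclusion is that $(Z,d)$ is a snowflake of a model space. Here the model can be any rank one boundary, and the hypotheses do not say which. Nothing is assumed about $d$ near the diagonal, so its Hausdorff dimension may exceed $n$. On the other hand, we require the action to preserve cross-ratios exactly.
\end{remark}

Applied to the sphere at infinity of a manifold, Theorem \ref{main} gives the expected form of Theorem \ref{bfl}.

\begin{theorem}\label{riem}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold of negative sectional curvature. If its horospherical distribution is a $C^2$ subbundle, then $M$ is locally symmetric.
\end{theorem}

\begin{remark}
Theorem \ref{main} includes the case $n=1$. Kinneberg asked whether Theorem \ref{kinneberg}, and the coarse entropy rigidity theorem he derived from it, hold in that case. A simple example (Proposition \ref{circle}) shows that they do not.
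\end{remark}

Let us describe the proof. Two derivatives in each variable are just enough to define a continuous curvature tensor $R$ on pairs of points of $Z$. In the Riemannian case it is the curvature of Kanai's connection \cite{Kan88}, and its formula is that of the Ma--Trudinger--Wang tensor \cite{MTW05}. The difficulty is that $R$ cannot be differentiated. We get around this with three observations.

First, the values of $R$ at the pairs containing a given point $z$ span an affine space $\cA_z$, and $R$ can be recovered from the bundle $\cA$ over $Z$. Second, each element of infinite order forces $R$ to be affine along the lines that it expands most. Third, as the element varies, these lines run in all directions, because otherwise $Z$ would carry an invariant foliation. Together these give an overdetermined elliptic system for $\cA$, from which we gain one derivative at a time.

Deducing smoothness from smoothness along several foliations is a familiar idea in hyperbolic dynamics; see \cite{Jou88}. Our last step, in which a Zariski closure produces a continuous group of symmetries, follows an idea of \cite{Gro88} and \cite{BFL92}. We do not use Theorem \ref{bfl} or the open-dense orbit theorem.

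Section \ref{definitions} fixes terminology. Section \ref{charts} constructs affine charts on $Z$, the tensor $R$, and the bundle $\cA$. Section \ref{bootstrap} contains the regularity argument, which is the main part of the proof. We complete the proof of Theorem \ref{main} in Section \ref{proofmain}, and we deduce Theorem \ref{riem} in Section \ref{geometry}.

\section{Definitions and Notation}\label{definitions}

Let $(Z,d)$ be a compact connected metric space with more than one point. We write $Z^{(2)}$ and $Z^{(3)}$ for the spaces of pairs and triples of distinct points, and we set
$$F(\xi,x)=\log d(\xi,x),\qquad (\xi,x)\in Z^{(2)}.$$

A homeomorphism $g$ of $Z$ is \emph{M\"obius} if it preserves the cross-ratio
$$\frac{d(x_1,x_3)\,d(x_2,x_4)}{d(x_1,x_4)\,d(x_2,x_3)}$$
of any four distinct points. Put $\Delta(\xi,x)=F(g\xi,gx)-F(\xi,x)$. If $g$ is M\"obius, then
\begin{equation}\label{sigma}
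\sigma_g(x)=\tfrac12\big(\Delta(x,a)+\Delta(x,b)-\Delta(a,b)\big)
\end{equation}
does not depend on the choice of distinct points $a,b\neq x$, and
\begin{equation}\label{mobius}
F(g\xi,gx)=F(\xi,x)+\sigma_g(\xi)+\sigma_g(x).
\end{equation}
The function $\sigma_g(x)$ is continuous in $(g,x)$, and $\sigma_{gh}(x)=\sigma_g(hx)+\sigma_h(x)$.

Suppose that $\Gamma$ acts on $Z$, and that its action on $Z^{(3)}$ is properly discontinuous and cocompact. By Bowditch's theorem \cite{Bow98}, $\Gamma$ is a non-elementary hyperbolic group and $Z$ is equivariantly homeomorphic to its boundary. We will use three standard consequences.
\begin{enumerate}
\item[(D1)] Every orbit is dense. In particular, a bounded, integer-valued, lower semicontinuous, $\Gamma$-invariant function on $Z$ is constant.
\item[(D2)] An element $\gamma$ of infinite order has two fixed points $\gamma^-$ and $\gamma^+$, and $\gamma^{\pm N}\to\gamma^{\pm}$ locally uniformly on $Z\setminus\{\gamma^\mp\}$ as $N\to\infty$. We call such elements \emph{loxodromic}. The points $\gamma^-$ are dense in $Z$.
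\item[(D3)] For every $\xi\in Z$ there are elements $g_j\in\Gamma$ and points $a\neq b$ such that $g_j\xi\to a$ and $g_j\to b$ locally uniformly on $Z\setminus\{\xi\}$. It follows that $g_j^{-1}\to\xi$ on $Z\setminus\{b\}$.
\end{enumerate}
Property (D3) is a qualitative form of the conformal elevator used in \cite{Kin15}.

\begin{definition}\label{c22}
Let $Z$ be a $C^2$ manifold. A metric $d$ inducing its topology is \emph{non-degenerate of class $C^{2,2}$} if, in local coordinates on $Z^{(2)}$, the derivatives $\partial_\xi^\alpha\partial_x^\beta F$ with $|\alpha|\leq 2$ and $|\beta|\leq 2$ exist and are continuous, and the matrix $\partial_\xi\partial_xF$ is invertible at every point.
\end{definition}

This condition is unaffected by $C^2$ changes of coordinates on $Z$. If $g$ is a diffeomorphism, then $g_*$ denotes the action of its derivative on vectors, covectors and tensors. If $\cA$ is an affine subspace of a vector space, then $\vec\cA$ is its direction space.

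The \emph{Bourdon metric} on the boundary of a $\CAT(-1)$-space with base-point $o$ is $e^{-(\xi,x)_o}$, where $(\xi,x)_o$ is the Gromov product. Isometries act on it by M\"obius maps, and a loxodromic isometry $\gamma$ has translation length $-2\sigma_\gamma(\gamma^+)$; see \cite{Bou95}. Rank one symmetric spaces are normalized to have maximal curvature $-1$. An action is \emph{geometric} if it is isometric, properly discontinuous and cocompact.

\section{Affine Charts and Curvature}\label{charts}

In this section and the next two, $Z$, $d$ and $\Gamma$ are as in Theorem \ref{main}. For $\xi\in Z$, define
$$p_\xi\colon Z\setminus\{\xi\}\to T^*_\xi Z,\qquad p_\xi(x)=\partial_\xi F(\xi,x).$$
This is a $C^2$ local diffeomorphism, with derivative
$$\omega_{\xi,x}=\partial_x\partial_\xi F(\xi,x)\colon T_xZ\to T_\xi^*Z.$$
Since $F$ is symmetric, $\omega_{x,\xi}$ is the transpose of $\omega_{\xi,x}$. We first check that M\"obius maps are affine with respect to the maps $p_\xi$.

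\begin{lemma}\label{affine}
Every M\"obius homeomorphism $g$ of $Z$ is a $C^2$ diffeomorphism, the function $\sigma_g$ is $C^2$, and
\begin{equation}\label{affineeq}
p_{g\xi}(gx)=g_*\big(p_\xi(x)+d\sigma_g(\xi)\big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $x\in Z$. The map $p_{gx}$ is open, so we can choose $\eta_0,\dots,\eta_n\neq gx$ whose images under it are affinely independent. The functions $F(\eta_i,\cdot)-F(\eta_0,\cdot)$, $1\leq i\leq n$, are then $C^2$ coordinates near $gx$. By \eqref{mobius}, their compositions with $g$ differ by constants from $F(g^{-1}\eta_i,\cdot)-F(g^{-1}\eta_0,\cdot)$. Hence $g$ is $C^2$ near $x$. The same applies to $g^{-1}$. Now \eqref{mobius} shows that $\sigma_g$ is $C^2$, and differentiating it in $\xi$ gives \eqref{affineeq}.
\end{proof}

\begin{lemma}\label{global}
For every $\xi$, the map $p_\xi$ is a diffeomorphism of $Z\setminus\{\xi\}$ onto $T^*_\xi Z$.
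\end{lemma}

\begin{proof}
Take $g_j,a,b$ as in (D3), and use coordinates near $a$ to identify the nearby cotangent spaces. By \eqref{affineeq}, we have $p_{g_j\xi}\circ g_j=L_j\circ p_\xi$ for some invertible affine maps $L_j$. The inverse function theorem gives a neighborhood $W$ of $b$ such that, for all large $j$, the map $p_{g_j\xi}$ is injective on $W$ and its image contains a fixed ball about $p_a(b)$.

If $p_\xi(x)=p_\xi(y)$, then for large $j$ the points $g_jx$ and $g_jy$ lie in $W$ and have the same image under $p_{g_j\xi}$. Thus $x=y$.

Next, $L_j\to p_a(b)$ pointwise on the image of $p_\xi$, which is open. As the $L_j$ are affine, they converge to $p_a(b)$ on all of $T_\xi^*Z$. So for any $p$ and all large $j$, the point $L_j(p)$ lies in the image of $p_{g_j\xi}$. This means that $p$ lies in the image of $p_\xi$.
\end{proof}

We call the maps $p_\xi$ the \emph{affine charts} of $Z$. Note that $Z$ is a topological sphere, and that $p_\xi(x)\to\infty$ exactly when $x\to\xi$.

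To compare different affine charts, fix local coordinates for $\xi$ and define $P_\xi\colon T_\xi^*Z\to\Sym^2T^*_\xi Z$ by
$$\partial_\xi^2F(\xi,x)=P_\xi(p_\xi(x)).$$
The map $P_\xi(p)$ and its first two derivatives in $p$ are continuous in $(\xi,p)$. If $\xi(t)$ is a $C^1$ path in the coordinate patch that avoids $x$, then $p(t)=p_{\xi(t)}(x)$ satisfies
\begin{equation}\label{ode}
\dot p=P_{\xi(t)}(p)\,\dot\xi(t).
\end{equation}
Since $Z\setminus\{x\}$ is connected, every transition map between affine charts is locally a composition of flow maps of such equations.

A $C^2$ change of coordinates transforms $P_\xi$ as a tensor, up to adding a linear function of $p$. Adding $\sigma(\xi)+\sigma(x)$ to $F$, with $\sigma$ of class $C^2$, translates $p$ and adds a constant to $P_\xi$. Hence the Hessian
$$\hat R_\xi=D^2P_\xi\colon T_\xi^*Z\to\cT_\xi,\qquad \cT_\xi=\Sym^2T_\xi Z\otimes\Sym^2T^*_\xi Z,$$
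does not depend on the coordinates. Moreover, $R_\xi(x)=\hat R_\xi(p_\xi(x))$ is continuous on $Z^{(2)}$ and satisfies
\begin{equation}\label{equiv}
R_{g\xi}(gx)=g_*R_\xi(x),\qquad g\in\Gamma.
\end{equation}
We regard elements of $\cT_\xi$ as symmetric bilinear maps on $T_\xi^*Z$ with values in $\Sym^2T_\xi^*Z$.

Although its definition treats them differently, $R$ is symmetric in the two points. Let indices before a comma denote derivatives in $\xi$, let those after it denote derivatives in $x$, and let $(F^{m,r})$ be the inverse of $(F_{r,m})$. Differentiating the identity $\partial_\xi^2F=P_\xi\circ p_\xi$ twice in $x$ gives
$$R_\xi(x)\big(\omega_{\xi,x}\partial_k,\ \omega_{\xi,x}\partial_l\big)_{ij}=F_{ij,kl}-\sum_{m,r}F_{ij,m}F^{m,r}F_{r,kl}.$$
The right side is unchanged when the roles of $\xi$ and $x$ are exchanged. Therefore
\begin{equation}\label{flip}
R_\xi(x)=\Omega_{\xi,x}R_x(\xi),
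\end{equation}
where $\Omega_{\xi,x}\colon\cT_x\to\cT_\xi$ is the isomorphism induced by $\omega_{\xi,x}\colon T_xZ\to T^*_\xi Z$, followed by the exchange of the two tensor factors. The maps $\Omega_{\xi,x}$ are $\Gamma$-equivariant. For fixed $\xi$, they are just the trivialization of $\cT$ given by the chart $p_\xi$.

We now pass from an object on $Z^{(2)}$ to one on $Z$. For $z\in Z$, let
$$\cA_z=\text{the affine span of }\{R_z(y):y\neq z\}\text{ in }\cT_z.$$

\begin{lemma}\label{span}
The spaces $\cA_z$ form a continuous $\Gamma$-invariant affine subbundle of $\cT$. For every $(\xi,x)\in Z^{(2)}$,
$$\cA_\xi\cap\Omega_{\xi,x}\cA_x=\{R_\xi(x)\}.$$
\end{lemma}

\begin{proof}
Invariance follows from \eqref{equiv}. The dimension of $\cA_z$ is lower semicontinuous, hence constant by (D1). If $R_z(y_0),\dots,R_z(y_r)$ is an affine basis of $\cA_z$, then the same points $y_l$ give an affine basis at all nearby points. So $\cA$ is continuous.

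By \eqref{flip}, the intersection contains $R_\xi(x)$. Suppose that $\tau\in\vec\cA_\xi$ and $\tau'\in\vec\cA_x$ satisfy $\tau=\Omega_{\xi,x}\tau'$. We must show that $\tau'=0$. Take $g_j,a,b$ as in (D3) for the point $\xi$. The vector $\tau$ is a linear combination of differences $R_\xi(y)-R_\xi(y')$, and
$$g_{j*}\big(R_\xi(y)-R_\xi(y')\big)=R_{g_j\xi}(g_jy)-R_{g_j\xi}(g_jy')\to R_a(b)-R_a(b)=0.$$
Thus $g_{j*}\tau\to 0$. Since $(g_j\xi,g_jx)\to(a,b)\in Z^{(2)}$, we also have $g_{j*}\tau'\to0$.

Choose $y_0,\dots,y_r\neq b$ such that the $R_b(y_l)$ form an affine basis of $\cA_b$. For large $j$ we can write
$$g_{j*}\tau'=\sum_l c_{jl}\big(R_{g_jx}(y_l)-R_{g_jx}(y_0)\big),\qquad c_{jl}\to0.$$
Applying $g_j^{-1}$, we get
$$\tau'=\sum_l c_{jl}\big(R_x(g_j^{-1}y_l)-R_x(g_j^{-1}y_0)\big).$$
The right side tends to $0$, because $g_j^{-1}y_l\to\xi\neq x$.
\end{proof}

\begin{remark}\label{smoothdep}
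The two subspaces in Lemma \ref{span} need not have complementary dimensions. Given $(\xi_0,x_0)$, choose a linear complement $C$ to $\vec\cA_{\xi_0}\oplus\Omega_{\xi_0,x_0}\vec\cA_{x_0}$ in $\cT_{\xi_0}$, and extend it to nearby fibers using coordinates. For $(\xi,x)$ near $(\xi_0,x_0)$, the point $R_\xi(x)$ is the transverse intersection of $\cA_\xi+C$ with $\Omega_{\xi,x}\cA_x$. It is therefore given by a $C^\infty$ function of these two subspaces.
\end{remark}

\section{Bootstrapping}\label{bootstrap}

This section proves the following proposition.

\begin{prop}\label{poly}
There is an integer $m_0$ such that every $P_\xi$ is a polynomial of degree at most $m_0$.
\end{prop}

The real work is to show that the maps $\hat R_\xi$ are smooth. We begin by finding directions along which they are affine. We then show that there are many such directions, and we use Lemma \ref{span} to combine them into one elliptic system.

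\subsection{The fastest directions}

Let $\gamma\in\Gamma$ be loxodromic, and put $\xi=\gamma^-$ and $V=T^*_\xi Z$. Translate the chart $p_\xi$ so that $\gamma^+$ is the origin. By \eqref{affineeq}, the map $\gamma^{-1}$ then acts on $V$ as the linear map $A=(\gamma^{-1})_*$. By (D2), all eigenvalues of $A$ have modulus greater than $1$. Equation \eqref{equiv} becomes
\begin{equation}\label{periodic}
\hat R_\xi(Ap)(Av,Aw)=(\Sym^2A)\,\hat R_\xi(p)(v,w).
\end{equation}
Let $E_\gamma\subset V$ be the real sum of the generalized eigenspaces of $A$ whose eigenvalues have maximal modulus.

\begin{lemma}\label{fast}
For $e\in E_\gamma$, the map $\hat R_\xi$ is affine on every line parallel to $e$. That is,
$$\hat R_\xi(p+te)=\hat R_\xi(p)+t\big(\hat R_\xi(p+e)-\hat R_\xi(p)\big),\qquad p\in V,\ t\in\R.$$
\end{lemma}

\begin{proof}
Let $\psi(p)$ be the restriction of the bilinear map $\hat R_\xi(p)$ to $E_\gamma\times E_\gamma$. By \eqref{periodic}, $\psi(Ap)=B\psi(p)$, where $B$ is the map induced by $A$ on $\operatorname{Hom}(\Sym^2E_\gamma,\Sym^2V)$. By the choice of $E_\gamma$, the eigenvalues of $B$ have modulus at most $1$. Hence $B^{-N}\tau\to0$ only for $\tau=0$. But by continuity,
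$$B^{-N}\big(\psi(p)-\psi(0)\big)=\psi(A^{-N}p)-\psi(0)\to0.$$
Thus $\psi$ is constant.

It follows that $\partial_e^2P_\xi$ is a constant $c$, and so
$$P_\xi(p+te)=(1-t)P_\xi(p)+tP_\xi(p+e)+\tfrac12(t^2-t)c.$$
Now take the Hessian in $p$.
\end{proof}

\subsection{The fastest directions fill the tangent space}

For $x\neq\gamma^-$, let
$$E_\gamma(x)=\omega_{\gamma^-,x}^{-1}E_\gamma\subset T_xZ.$$
This is a $C^1$ distribution on $Z\setminus\{\gamma^-\}$, constant in the chart $p_{\gamma^-}$. It satisfies $g_*E_\gamma(x)=E_{g\gamma g^{-1}}(gx)$ for $g\in\Gamma$.

\begin{lemma}\label{irreducible}
For every $x\in Z$, the subspaces $E_\gamma(x)$ with $\gamma^-\neq x$ span $T_xZ$.
\end{lemma}

\begin{proof}
Let $\cE_x$ be their span. Its dimension is lower semicontinuous and invariant, hence constant. So $\cE$ is a $\Gamma$-invariant $C^1$ distribution on $Z$. The Lie bracket of sections defines a continuous tensor $\beta_x\colon\cE_x\times\cE_x\to T_xZ/\cE_x$. It is invariant because $\Gamma$ acts by $C^2$ diffeomorphisms.

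We claim that $\beta=0$. Work in the chart of a loxodromic $\gamma$, as above. For $e\in E_\gamma$ and $w\in\cE_p$, invariance gives
$$\beta_p(e,w)=A^N\beta_{A^{-N}p}(A^{-N}e,A^{-N}w).$$
As $\beta$ is bounded near the origin, the right side has norm at most a constant times $\|A^N\|\,|A^{-N}e|\,|A^{-N}w|$. The product of the first two factors grows at most polynomially, and the third decays exponentially. Hence $\beta_p(e,w)=0$. The spaces $E_\gamma(x)$ span $\cE_x$, so the claim follows.

Suppose that $\cE$ has codimension $c>0$. Fix a loxodromic $\gamma$ and a non-zero $e\in E_\gamma$, and let $\xi=\gamma^-$. The Frobenius theorem for $C^1$ distributions \cite[Chapter VI]{Har64} gives a neighborhood $W$ of $\xi$ and a $C^1$ submersion $h\colon W\to\R^c$ with $\ker dh=\cE$.

Let $O$ be a bounded open set in $T_\xi^*Z$. By Lemma \ref{global}, there is $T$ such that the rays $t\mapsto p_\xi^{-1}(p+te)$, with $p\in O$ and $t\geq T$, all lie in $W$ and converge to $\xi$. They are tangent to $\cE$, so $h$ equals $h(\xi)$ along each of them. Then $h$ is constant on the open set $p_\xi^{-1}(O+Te)$, which is impossible for a submersion.
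\end{proof}

The expanding dynamics allow us to localize this statement.

\begin{lemma}\label{dense}
Let $x\in Z$ and let $k\in T_x^*Z$ be non-zero. Then the points $\gamma^-\neq x$ for which $k$ does not annihilate $E_\gamma(x)$ are dense in $Z$.
\end{lemma}

\begin{proof}
Otherwise there is a non-empty open set $W\subset Z\setminus\{x\}$ such that $k$ annihilates $E_\gamma(x)$ whenever $\gamma^-\in W$. Choose a loxodromic $g$ with $g^-\in W$, and put $y=g^+$. Then $g^Nx\to y$. Along a subsequence, suitable multiples of $g^N_*k$ converge to a non-zero $k'\in T^*_yZ$.

Let $\gamma$ be any loxodromic element with $\gamma^-\neq y$. For large $N$, the repelling point $g^{-N}\gamma^-$ of $g^{-N}\gamma g^N$ lies in $W$. Hence $g^N_*k$ annihilates $E_\gamma(g^Nx)$. In the limit, $k'$ annihilates $E_\gamma(y)$. This contradicts Lemma \ref{irreducible} at the point $y$.
\end{proof}

\subsection{A regularity lemma}

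We need a fact about first order elliptic systems. It is proved by standard methods, but since our solution is at first only continuous, we give the argument.

\begin{lemma}\label{elliptic}
Let $B^1,\dots,B^n$ be smooth vector-valued functions of vector variables $(\theta,u)$, defined near $(\theta_0,u_0)$. Put $a^j=\partial_uB^j(\theta_0,u_0)$, and assume that $\sum_jk_ja^j$ is injective for every non-zero $k\in\R^n$. Let $\theta\in C^1$ and $u,b\in C^0$ be defined near $0\in\R^n$, with $\theta(0)=\theta_0$ and $u(0)=u_0$. Suppose that
$$\sum_j\partial_j\big[B^j(\theta,u)\big]=b$$
in the sense of distributions. Then the following hold near $0$.
\begin{enumerate}
\item[\textup{(i)}] $u$ belongs to $W^{1,2n}$, and hence to $C^{0,1/2}$.
\item[\textup{(ii)}] If $\theta\in C^{m+1,1/2}$ and $u,b\in C^{m,1/2}$ for some $m\geq0$, then $u\in C^{m+1,1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
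(i) Put $q=2n$. By the injectivity of the symbol and Mikhlin's multiplier theorem, every $w\in L^q(\R^n)$ satisfies
\begin{equation}\label{mikhlin}
\|w\|_{L^q}\leq C\Big(\Big\|\sum_ja^j\partial_jw\Big\|_{W^{-1,q}}+\|w\|_{W^{-1,q}}\Big).
\end{equation}
Let $\Delta_h$ be a difference quotient in a coordinate direction. The mean value theorem gives
$$\Delta_h\big[B^j(\theta,u)\big]=a_h^j\,\Delta_hu+r_h^j,$$
with $r_h^j$ bounded uniformly in $h$. Since $u$ is continuous, we can make $|a_h^j-a^j|$ as small as we like by restricting to a small ball about $0$ and to small $h$. Let $\chi$ be a smooth cutoff function supported in this ball and equal to $1$ near $0$. For $w=\chi\Delta_hu$, the equation gives
$$\sum_ja^j\partial_jw=\sum_j\partial_j\big((a^j-a^j_h)w\big)-\sum_j\partial_j(\chi r_h^j)+\chi\Delta_hb+\sum_j(\partial_j\chi)\,\Delta_h\big[B^j(\theta,u)\big].$$
Difference quotients of a bounded function are locally bounded in $W^{-1,q}$, uniformly in $h$. So the last three terms are uniformly bounded in $W^{-1,q}$, and so is $w$. The first term can be absorbed into the left side of \eqref{mikhlin}. Hence $\|w\|_{L^q}$ is bounded independently of $h$. This proves that $u\in W^{1,q}$ near $0$, and Morrey's embedding gives the H\"older continuity.

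(ii) By (i) we may apply the chain rule, which gives
$$\sum_j\partial_uB^j(\theta,u)\,\partial_ju=b-\sum_j\partial_\theta B^j(\theta,u)\,\partial_j\theta.$$
The coefficients and the right side are in $C^{m,1/2}$. Apply the operator $\sum_l(a^l)^T\partial_l$. The result is a second order system in divergence form. At $0$ its principal symbol is the quadratic form $v\mapsto|\sum_jk_ja^jv|^2$, so it satisfies the Legendre--Hadamard condition near $0$. The interior Schauder estimates for such systems \cite[Chapter 5]{GM12} give $u\in C^{m+1,1/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{poly}}

\emph{Step 1: an elliptic system for $\cA$.} Fix $x_0\in Z$ and an affine chart around it. Call its coordinate $y\in\R^n$, translated so that $x_0$ corresponds to $0$, and use it to trivialize $\cT$. Split the fiber as $\cT'\oplus\cT''$, with $\cT'=\vec\cA_{x_0}$. Near $x_0$, the space $\cA_x$ is the graph of an affine map $u(y)\colon\cT'\to\cT''$ that depends continuously on $y$.

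Let $k\in T_{x_0}^*Z$ be non-zero. By Lemma \ref{dense} and the continuity of $R_{x_0}$, the space $\cA_{x_0}$ is affinely spanned by finitely many points $R_{x_0}(\gamma^-)$ for which $k$ does not annihilate $E_\gamma(x_0)$. The same elements $\gamma$ work for all covectors near $k$. By compactness of the unit sphere, we find loxodromic elements $\gamma_1,\dots,\gamma_s$, with $\xi_i=\gamma_i^-\neq x_0$, and vectors $e_i\in E_{\gamma_i}$ that have the following property. Let $\phi_i$ be the map $p_{\xi_i}$ written in the coordinate $y$, and let $X_i=(D\phi_i)^{-1}e_i$. Then for every $k\neq0$,
\begin{equation}\label{spanning}
\text{the points }R_{x_0}(\xi_i)\text{ with }k(X_i(0))\neq0\text{ affinely span }\cA_{x_0}.
\end{equation}

Put $r_i=\hat R_{\xi_i}\circ\phi_i$. By Lemma \ref{fast}, this function has the continuous derivative
$$g_i=\hat R_{\xi_i}(\phi_i+e_i)-\hat R_{\xi_i}(\phi_i)$$
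along the $C^1$ vector field $X_i$. Thus, in the sense of distributions,
\begin{equation}\label{system}
\sum_j\partial_j\big(X_i^j\,r_i\big)=g_i+(\dvg X_i)\,r_i,\qquad 1\leq i\leq s.
\end{equation}
The map $\Omega_{\xi_i,x}$ is determined by $D\phi_i(y)$. So Remark \ref{smoothdep} shows that $r_i=\Psi_i(D\phi_i,u)$ near $0$, for a smooth function $\Psi_i$. Hence \eqref{system} has the form considered in Lemma \ref{elliptic}, with $\theta=(D\phi_1,\dots,D\phi_s)$.

We check that it is elliptic. Its symbol at $k$ sends an affine map $\dot u\colon\cT'\to\cT''$ to
$$\big(k(X_i(0))\;\partial_u\Psi_i\cdot\dot u\big)_{1\leq i\leq s}.$$
Hold $\theta=\theta(0)$ fixed and let $u$ vary. By construction, $\Omega_{\xi_i,x_0}^{-1}\Psi_i$ is a point $(t_i(u),u(t_i(u)))$ on the graph of $u$. At $u=u(0)$ this point is $R_{x_0}(\xi_i)$. If its derivative in the direction $\dot u$ is zero, then the derivative of $t_i$ is zero, and therefore $\dot u(t_i)=0$. So if $\dot u$ is in the kernel of the symbol at $k\neq0$, then by \eqref{spanning} it vanishes on a set that affinely spans $\cT'$. Thus $\dot u=0$.

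\medskip
\emph{Step 2: smoothness.} We prove the following statements for all $m\geq0$.
\begin{enumerate}
\item[$(a_m)$] The transition maps between affine charts are $C^{m+1,1/2}$. Near any pair $(\xi_0,x_0)$, the maps $p_\xi\circ p_{\xi_0}^{-1}$ and their inverses have $C^{m+1,1/2}$ bounds that are uniform for $\xi$ near $\xi_0$.
\item[$(b_m)$] The bundle $\cA$ is $C^{m,1/2}$ in the affine charts.
\end{enumerate}
Statement $(a_0)$ holds because the first two derivatives of $p_\xi(x)$ in $x$ are continuous in $(\xi,x)$. Statement $(b_0)$ follows from Step 1 and Lemma \ref{elliptic}(i), since $x_0$ was arbitrary.

Assume $(a_m)$ and $(b_m)$. The expression of $\cA$ in the chart $p_\xi$ is $\Omega_{\xi,x}\cA_x$. As a function of $p=p_\xi(x)$, it is $C^{m,1/2}$, locally uniformly in $(\xi,p)$. By Remark \ref{smoothdep}, the same is true of $\hat R_\xi$. Hence $P_\xi$ is $C^{m+2,1/2}$ in $p$, locally uniformly in $(\xi,p)$. The flow maps of \eqref{ode} inherit this regularity, with uniform bounds along short coordinate segments. This proves $(a_{m+1})$.

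In \eqref{system} we now have $\theta\in C^{m+1,1/2}$, while $u$ and the right side are in $C^{m,1/2}$. Lemma \ref{elliptic}(ii) gives $(b_{m+1})$. This completes the induction, and it shows along the way that every $\hat R_\xi$ is $C^\infty$.

\medskip
\emph{Step 3: polynomiality.} Fix one loxodromic $\gamma$, and let $\xi=\gamma^-$. Iterating \eqref{periodic} and differentiating $m$ times gives
$$\|D^m\hat R_\xi(p)\|\leq C_m\,\|A^N\|^2\,\|A^{-N}\|^{m+2}\,\|D^m\hat R_\xi(A^{-N}p)\|.$$
If $m$ is large enough, the right side tends to $0$ as $N\to\infty$. So $\hat R_\xi$ is a polynomial of degree less than $m$.

The set of $\eta\in Z$ for which $\hat R_\eta$ is a polynomial of degree less than $m$ is closed, because $\hat R$ is continuous. It is $\Gamma$-invariant by \eqref{affineeq} and \eqref{equiv}. By (D1), it is all of $Z$. The proposition follows, with $m_0=m+1$. \qed

\section{Proof of Theorem \ref{main}}\label{proofmain}

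We first use Proposition \ref{poly} to make the cross-ratio real analytic. For $(\xi,x)\in Z^{(2)}$, let
$$\Phi_{\xi,x}(\eta,y)=F(\eta,y)-F(\eta,x)-F(\xi,y)+F(\xi,x),$$
defined for $\eta\neq x$, $y\neq\xi$ and $\eta\neq y$.

\begin{lemma}\label{analytic}
The affine charts form a real analytic atlas on $Z$. In this atlas,
\begin{enumerate}
\item[\textup{(i)}] $F(\cdot,y)-F(\cdot,y')$ is analytic on $Z\setminus\{y,y'\}$, and
\item[\textup{(ii)}] $\Phi_{\xi,x}$ is jointly analytic near $(\xi,x)$.
\end{enumerate}
In particular, $\omega$ is analytic on $Z^{(2)}$.
\end{lemma}

\begin{proof}
The right side of \eqref{ode} is a polynomial in $p$ whose coefficients are continuous in $t$. So its solutions extend holomorphically in the initial value, uniformly on compact time intervals. This proves that the transition maps are analytic. It also shows that
$$F(\xi(1),\cdot)-F(\xi(0),\cdot)=\int_0^1p_{\xi(t)}(\cdot)\big(\dot\xi(t)\big)\,dt$$
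is analytic away from the path. The path can be chosen to avoid any given point other than its ends. As $F$ is symmetric, (i) follows.

For (ii), take analytic coordinates $\eta$ centered at $\xi$. Put $\tilde F(\eta,y)=F(\eta,y)-F(\eta,x)$ and $\tilde p_\eta(y)=\partial_\eta\tilde F(\eta,y)$. Then
$$\partial_\eta^2\tilde F(\eta,y)=\tilde P_\eta(\tilde p_\eta(y)),$$
where $\tilde P_\eta$ is a polynomial of degree at most $m_0$. By Lemma \ref{global}, we can choose finitely many points $y_l$ such that the points $\tilde p_\xi(y_l)$ form an interpolation set for polynomials of this degree. By (i), both $\tilde p_\eta(y_l)$ and $\partial_\eta^2\tilde F(\eta,y_l)$ are analytic in $\eta$ near $\xi$. Cramer's rule then shows that the coefficients of $\tilde P_\eta$ are analytic in $\eta$.

Now $t\mapsto\tilde p_{t\eta}(y)$ solves the analytic equation $\dot p=\tilde P_{t\eta}(p)\eta$ with initial value $\tilde p_\xi(y)$. It is therefore jointly analytic in $(t,\eta,y)$, and so
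$$\Phi_{\xi,x}(\eta,y)=\int_0^1\tilde p_{t\eta}(y)(\eta)\,dt$$
is jointly analytic near $(\xi,x)$. Its mixed derivative is $\omega$.
\end{proof}

Let $G$ be the group of all M\"obius homeomorphisms of $(Z,d)$, with the topology of uniform convergence. Analyticity lets us enlarge a cyclic subgroup of $\Gamma$ to a continuous subgroup of $G$.

\begin{lemma}\label{connected}
The group $G$ is not totally disconnected.
\end{lemma}

\begin{proof}
Fix a loxodromic $\gamma$, and put $\xi=\gamma^-$, $x=\gamma^+$ and $\Phi=\Phi_{\xi,x}$. Use the chart $p_x-p_x(\xi)$ for the first variable of $\Phi$, and the chart $p_\xi-p_\xi(x)$ for the second. The element $\gamma$ is linear in both charts, so it defines an element of $\GL(T_x^*Z)\times\GL(T^*_\xi Z)$. Let $H$ be the real Zariski closure of the group that this element generates. Then $H$ is commutative. It is an infinite real algebraic group, so it has positive dimension.

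The function $\Phi$ is invariant under $\gamma$. Hence each homogeneous term of its Taylor series at $(\xi,x)$ is invariant under $H$. An element of $H$ gives two homeomorphisms $h_1$ and $h_2$ of $Z$, linear in the first and in the second chart respectively. Both fix $\xi$ and $x$, and both commute with $\gamma$. By Lemma \ref{analytic}(ii),
\begin{equation}\label{local}
\Phi(h_1\eta,h_2y)=\Phi(\eta,y)\qquad\text{for $(\eta,y)$ near $(\xi,x)$.}
\end{equation}

We claim that $h_1=h_2$. Fix $y\neq x$ close to $x$, and put $y^*=h_1^{-1}h_2y$. As a function of $\eta$, the right side of \eqref{local} is analytic on $Z\setminus\{x,y\}$ and tends to $-\infty$ at $y$. The left side is analytic on $Z\setminus\{x,y^*\}$ and tends to $-\infty$ at $y^*$. Follow a path in $Z\setminus\{x\}$ from $\xi$ to $y$ until it first meets $\{y,y^*\}$. Up to that time the two functions agree, by analytic continuation. So both tend to $-\infty$ there, and $y^*=y$. Thus $h_1=h_2$ near $x$. Since both maps commute with $\gamma$, the claim follows from (D2).

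The map $h=h_1=h_2$ is linear in two charts that cover $Z$, so it is an analytic diffeomorphism. By \eqref{local}, it preserves $\omega$ near $(\xi,x)$. As $Z^{(2)}$ is connected, it preserves $\omega$ everywhere. Therefore the symmetric function $\Delta(\eta,y)=F(h\eta,hy)-F(\eta,y)$ has vanishing mixed derivative.

It follows that $\Delta(\eta,\cdot)-\Delta(\eta',\cdot)$ is locally constant on $Z\setminus\{\eta,\eta'\}$. If $n\geq2$, this set is connected, and so $h$ is M\"obius. If $n=1$, take four points $z_1,z_2,z_3,z_4$ in cyclic order. Using $\{\eta,\eta'\}=\{z_1,z_2\}$ and then $\{\eta,\eta'\}=\{z_2,z_3\}$, we find that
$$\Delta(z_1,z_4)+\Delta(z_2,z_3)=\Delta(z_1,z_3)+\Delta(z_2,z_4)=\Delta(z_1,z_2)+\Delta(z_3,z_4).$$
Again $h$ is M\"obius. We have constructed a continuous injective homomorphism $H\to G$, and this proves the lemma.
\end{proof}

To identify $G$, we use the structure theory of locally compact hyperbolic groups.

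\begin{theorem}[Carette--Dreesen \cite{CD14}; Caprace--Cornulier--Monod--Tessera {\cite[Proposition 5.10]{CCMT15}}]\label{lc}
Let $G$ be a locally compact group that acts continuously on a perfect compact metrizable space $Z$, properly and cocompactly on triples. Then $G$ is hyperbolic, and $Z$ is equivariantly homeomorphic to $\bdry G$. If $G$ is not amenable, then it has a maximal compact normal subgroup $W$, and $G/W$ is either totally disconnected or isomorphic to an open subgroup of $\Isom(S)$, for a rank one symmetric space $S$ of non-compact type.
\end{theorem}

Our group satisfies these hypotheses. Indeed, suppose that $g\in G$ maps some $\delta$-separated triple to a $\delta$-separated triple. Given $x$, choose $a$ and $b$ in \eqref{sigma} from the first triple, both at distance at least $\delta/2$ from $x$. This bounds $\sigma_g$ from above in terms of $\delta$ and the diameter of $Z$. The same holds for $g^{-1}$, so these maps $g$ are uniformly bi-Lipschitz. By the Arzel\`a--Ascoli theorem, $G$ is locally compact and acts properly on triples. It contains the image of $\Gamma$, so it acts cocompactly on triples and is not amenable.

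A compact normal subgroup of $G$ moves the points of $G$ a bounded distance, and so acts trivially on $\bdry G=Z$. Hence $W$ is trivial. By Lemma \ref{connected}, $G$ is an open subgroup of some $\Isom(S)$, and there is a $G$-equivariant homeomorphism $f\colon Z\to\bdry S$. The resulting action of $\Gamma$ on $S$ is geometric, because it is properly discontinuous and cocompact on triples.

It remains to compare the metrics. Identify $Z$ with $\bdry S$ by means of $f$. Let $G^0$ be the identity component of $G$, and let $K\subset G^0$ be the stabilizer of the base-point of $\rho$. By \eqref{mobius},
$$\bar F(\xi,x)=\int_KF(k\xi,kx)\,dk=F(\xi,x)+a(\xi)+a(x)$$
for a continuous function $a$. Both $\bar F$ and $\log\rho$ satisfy \eqref{mobius}, with cocycles $\bar\sigma$ and $\sigma^0$ that vanish on $K$.

Fix $z\in Z$, and let $G^0_z$ be its stabilizer. The maps $g\mapsto\bar\sigma_g(z)$ and $g\mapsto\sigma^0_g(z)$ are continuous homomorphisms $G^0_z\to\R$, and the second is non-zero. The group $G^0_z$ is a minimal parabolic subgroup of a rank one group, so such homomorphisms form a one-dimensional space. Thus $\bar\sigma_g(z)=\e\sigma_g^0(z)$ on $G_z^0$, for some $\e\in\R$. Since $K$ is transitive on $Z$ and $G^0=KG^0_z$, the cocycle identity gives $\bar\sigma=\e\sigma^0$ on all of $G^0\times Z$.

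Consequently $\bar F-\e\log\rho$ is $G^0$-invariant. As $G^0$ is transitive on $Z^{(2)}$, it is constant. This is the formula in Theorem \ref{main}. We have $\e>0$ because $d$ and $\rho$ both vanish on the diagonal. Finally, $(\bdry S,\rho)$ contains a round circle, and subdividing an arc of it shows that $\e>1$ would violate the triangle inequality for $d$. This completes the proof. \qed

\section{Rigidity in Riemannian Geometry}\label{geometry}

Let $M$ be a closed negatively curved manifold, scaled to have curvature at most $-1$, and fix $o\in\tilde M$. We identify $Z=\bdry\tilde M$ with the unit sphere in $T_o\tilde M$, and give it the smooth structure of that sphere.

\subsection{Busemann functions}

For $\xi\in Z$, let $B(\xi,\cdot)$ be the Busemann function that vanishes at $o$. It is $C^2$ \cite{HIH77}, and its gradient $v(\xi,q)$ is the unit vector at $q$ that points away from $\xi$. Every unit vector $v$ is of this form for a unique pair $(\xi,q)$. Let $U(v)$ be the Hessian of $B(\xi,\cdot)$ at $q$. It vanishes on $v$ and is positive definite on $v^\perp$.

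In the splitting given by the Levi-Civita connection, the strong unstable space at $v$ is the graph of $U(v)$ over $v^\perp$. So the horospherical distribution is $C^2$ exactly when $U$ is a $C^2$ function on the unit tangent bundle.

\begin{lemma}\label{bourdon}
If $U$ is $C^2$, then the Bourdon metric on $Z$ is non-degenerate of class $C^{2,2}$.
\end{lemma}

\begin{proof}
Along the geodesic segment $c$ from $o$ to $q$, the field $v=v(\xi,c(t))$ satisfies
$$\nabla_{\dot c}\,v=U(v)\dot c.$$
This is a $C^2$ differential equation on the unit tangent bundle, with $q$ as a parameter. Hence $v(\xi,q)$ is jointly $C^2$, and $\xi\mapsto v(\xi,q)$ is a $C^2$ diffeomorphism onto the unit sphere at $q$. Integrating $\langle v,\dot c\rangle$ shows that $B$ is jointly $C^2$, and so is its Hessian $U(v(\xi,q))$. In local coordinates, then,
\begin{equation}\label{busemann}
B,\quad \partial_qB,\quad\partial_q^2B\qquad\text{are all $C^2$ functions of $(\xi,q)$.}
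\end{equation}

Fix $(\xi_0,x_0)\in Z^{(2)}$. Let $\Sigma$ be a small hypersurface that crosses the geodesic from $\xi_0$ to $x_0$ orthogonally. From now on we restrict $q$ to $\Sigma$. For nearby $(\xi,x)$, let $q=q(\xi,x)$ be the point at which the geodesic from $\xi$ to $x$ meets $\Sigma$. Then
$$2F(\xi,x)=-2(\xi,x)_o=B(\xi,q)+B(x,q).$$
The point $q$ is a critical point of $B(\xi,\cdot)+B(x,\cdot)$. The Hessian of this function on $\Sigma$,
$$Q=\partial_q^2B(\xi,q)+\partial_q^2B(x,q),$$
is positive definite. By \eqref{busemann} and the implicit function theorem, $q(\xi,x)$ is $C^2$. Writing $J=\partial_\xi\partial_qB$ and differentiating, we obtain
\begin{align*}
2\,\partial_\xi F&=\partial_\xi B(\xi,q),\\
2\,\partial_\xi^2F&=\partial_\xi^2B(\xi,q)-J(\xi,q)^TQ^{-1}J(\xi,q),\\
2\,\partial_\xi\partial_xF&=-J(\xi,q)^TQ^{-1}J(x,q).
\end{align*}

By \eqref{busemann}, each of $\partial_\xi B$, $\partial_\xi^2B$ and $J$ has two continuous derivatives in $q$, and $Q$ is $C^2$ in all its arguments. So $F$, $\partial_\xi F$ and $\partial_\xi^2F$ have two derivatives in $x$ that are continuous in $(\xi,x)$.

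At $(\xi_0,x_0)$, the matrices $J(\xi_0,q)$ and $J(x_0,q)$ are invertible. Indeed, they represent derivatives of the diffeomorphism $v(\cdot,q)$ at two points where the tangent space of the unit sphere is $T_q\Sigma$. Hence $\partial_\xi\partial_xF$ is invertible.
\end{proof}

\subsection{Proof of Theorem \ref{riem}}

We will use the marked length spectrum rigidity of locally symmetric manifolds.

\begin{theorem}[Otal \cite{Ota90}, Croke \cite{Cro90}; Hamenst\"adt \cite{Ham99}, using \cite{BCG95}]\label{mls}
Let $M$ and $M_0$ be closed negatively curved manifolds, with $M_0$ locally symmetric. If there is an isomorphism of their fundamental groups that preserves translation lengths, then $M$ and $M_0$ are isometric.
\end{theorem}

The group $\Gamma=\pi_1(M)$ acts on $Z$ by M\"obius maps of the Bourdon metric, properly discontinuously and cocompactly on triples. By Lemma \ref{bourdon}, Theorem \ref{main} applies. It gives a geometric action of $\Gamma$ on a rank one symmetric space $S$. This action is free because $\Gamma$ is torsion-free, so $M_0=S/\Gamma$ is a closed locally symmetric manifold.

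The formula in Theorem \ref{main} shows that the cocycles of the two Bourdon metrics are related by
$$\sigma_\gamma(x)=\e\,\sigma_\gamma^0(f(x))+\log\varphi(\gamma x)-\log\varphi(x).$$
Taking $x=\gamma^+$, we see that the translation length of $\gamma$ in $\tilde M$ is $\e$ times its translation length in $S$. By Theorem \ref{mls}, $M$ is isometric to $M_0$ with its metric rescaled by $\e$. \qed

\subsection{The circle}

We end with the two questions about $n=1$ that are raised at the ends of Sections 5 and 6 of \cite{Kin15}. The following example is elementary, and it may be known to experts. It shows that on the circle, conditions on dimension and length cannot take the place of differentiability. We use the asymptotic upper curvature bounds $\AC_u(\kappa)$ of \cite{BF06}.

\begin{prop}\label{circle}
Let $M$ be a closed surface of non-constant negative curvature, scaled to have entropy $1$. Let $X=\tilde M$ and $\Gamma=\pi_1(M)$. Then $\bdry X$ has a visual metric $\delta$ of parameter $1$ that makes it isometric to a circle with its arc-length metric. In particular, $X$ is an $\AC_u(-1)$-space, and $\Gamma$ acts on this circle cocompactly on triples, distorting cross-ratios by a bounded factor.

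Nevertheless, this action is not bi-Lipschitz conjugate to a M\"obius action on $\Sp^1$. Nor is there a rough isometry $\Hy^2\to X$ that is roughly equivariant for a geometric action of $\Gamma$ on $\Hy^2$.
\end{prop}

\begin{proof}
Let $d$ be a visual metric of some parameter $\e$. It is Ahlfors $1/\e$-regular \cite{Coo93}; let $\mu$ be the corresponding Hausdorff measure. Since $X$ is quasi-isometric to $\Hy^2$, the space $(\bdry X,d)$ is a quasisymmetric image of $\Sp^1$. So there is a constant $C$ such that any two points $x,y$ bound an arc of diameter at most $Cd(x,y)$.

Let $\delta(x,y)$ be the smaller of the measures of the two arcs between $x$ and $y$. This makes $\bdry X$ a circle of length $\mu(\bdry X)$, and $\delta(x,y)$ is at most a constant times $d(x,y)^{1/\e}$.

For the reverse bound, let $I$ be either arc. It contains a point $z$ with $d(z,x)=d(z,y)\geq d(x,y)/2$. Any arc from $z$ to a point outside $I$ contains $x$ or $y$. Hence $I$ contains the open ball of radius $d(x,y)/(2C)$ about $z$, and $\mu(I)$ is at least a constant times $d(x,y)^{1/\e}$. Thus $\delta$ is visual of parameter $1$. By \cite[Theorem 1.5]{BF06}, $X$ is $\AC_u(-1)$. The statements about triples and cross-ratios hold for every visual metric.

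Let $\gamma\in\Gamma$ have translation length $\ell>0$, and let $y$ be a point that $\gamma$ does not fix. Then $\delta(\gamma^Ny,\gamma^+)$ is comparable to $e^{-N\ell}$. So a bi-Lipschitz conjugacy to a M\"obius action would give a geometric action on $\Hy^2$ with the same translation lengths as the action on $X$. So would a roughly equivariant rough isometry. By Theorem \ref{mls}, $M$ would then have constant curvature.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFL92} Y. Benoist, P. Foulon, and F. Labourie, \emph{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. \textbf{5} (1992), 33--74.

\bibitem{BCG95} G. Besson, G. Courtois, and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem{BF06} M. Bonk and T. Foertsch, \emph{Asymptotic upper curvature bounds in coarse geometry}, Math. Z. \textbf{253} (2006), 753--785.

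\bibitem{BK02} M. Bonk and B. Kleiner, \emph{Rigidity for quasi-M\"obius group actions}, J. Differential Geom. \textbf{61} (2002), 81--106.

\bibitem{Bou95} M. Bourdon, \emph{Structure conforme au bord et flot g\'eod\'esique d'un $\CAT(-1)$-espace}, Enseign. Math. \textbf{41} (1995), 63--102.

\bibitem{Bou96} M. Bourdon, \emph{Sur le birapport au bord des $\CAT(-1)$-espaces}, Publ. Math. IH\'ES \textbf{83} (1996), 95--104.

\bibitem{Bow98} B. Bowditch, \emph{A topological characterisation of hyperbolic groups}, J. Amer. Math. Soc. \textbf{11} (1998), 643--667.

\bibitem{CCMT15} P.-E. Caprace, Y. Cornulier, N. Monod, and R. Tessera, \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. \textbf{17} (2015), 2903--2947.

\bibitem{CD14} M. Carette and D. Dreesen, \emph{Locally compact convergence groups and $n$-transitive actions}, Math. Z. \textbf{278} (2014), 795--827.

\bibitem{Coo93} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. \textbf{159} (1993), 241--270.

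\bibitem{Cro90} C. Croke, \emph{Rigidity for surfaces of non-positive curvature}, Comment. Math. Helv. \textbf{65} (1990), 150--169.

\bibitem{FK89} R. Feres and A. Katok, \emph{Invariant tensor fields of dynamical systems with pinched Lyapunov exponents and rigidity of geodesic flows}, Ergodic Theory Dynam. Systems \textbf{9} (1989), 427--432.

\bibitem{Ghy87} \'E. Ghys, \emph{Flots d'Anosov dont les feuilletages stables sont diff\'erentiables}, Ann. Sci. \'Ecole Norm. Sup. \textbf{20} (1987), 251--270.

\bibitem{GM12} M. Giaquinta and L. Martinazzi, \emph{An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs}, 2nd ed., Edizioni della Normale, Pisa, 2012.

\bibitem{Gro88} M. Gromov, \emph{Rigid transformations groups}, G\'eom\'etrie diff\'erentielle (Paris, 1986), Hermann, Paris, 1988, 65--139.

\bibitem{GT87} M. Gromov and W. Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. \textbf{89} (1987), 1--12.

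\bibitem{Ham90} U. Hamenst\"adt, \emph{Entropy-rigidity of locally symmetric spaces of negative curvature}, Ann. of Math. \textbf{131} (1990), 35--51.

\bibitem{Ham95} U. Hamenst\"adt, \emph{Invariant two-forms for geodesic flows}, Math. Ann. \textbf{301} (1995), 677--698.

\bibitem{Ham99} U. Hamenst\"adt, \emph{Cocycles, symplectic structures and intersection}, Geom. Funct. Anal. \textbf{9} (1999), 90--140.

\bibitem{Har64} P. Hartman, \emph{Ordinary differential equations}, Wiley, New York, 1964.

\bibitem{Has92} B. Hasselblatt, \emph{Bootstrapping regularity of the Anosov splitting}, Proc. Amer. Math. Soc. \textbf{115} (1992), 817--819.

\bibitem{Has02} B. Hasselblatt, \emph{Hyperbolic dynamical systems}, Handbook of dynamical systems, Vol. 1A, North-Holland, Amsterdam, 2002, 239--319.

\bibitem{HIH77} E. Heintze and H.-C. Im Hof, \emph{Geometry of horospheres}, J. Differential Geom. \textbf{12} (1977), 481--491.

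\bibitem{HK90} S. Hurder and A. Katok, \emph{Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. IH\'ES \textbf{72} (1990), 5--61.

\bibitem{Jou88} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana \textbf{4} (1988), 187--193.

\bibitem{Kan88} M. Kanai, \emph{Geodesic flows of negatively curved manifolds with smooth stable and unstable foliations}, Ergodic Theory Dynam. Systems \textbf{8} (1988), 215--239.

\bibitem{Kin15} K. Kinneberg, \emph{Rigidity for quasi-M\"obius actions on fractal metric spaces}, J. Differential Geom. \textbf{100} (2015), 349--388; arXiv:1308.0639.

\bibitem{MTW05} X.-N. Ma, N. Trudinger, and X.-J. Wang, \emph{Regularity of potential functions of the optimal transportation problem}, Arch. Ration. Mech. Anal. \textbf{177} (2005), 151--183.

\bibitem{Mos73} G. D. Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Studies \textbf{78}, Princeton University Press, 1973.

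\bibitem{MS80} G. D. Mostow and Y.-T. Siu, \emph{A compact K\"ahler surface of negative curvature not covered by the ball}, Ann. of Math. \textbf{112} (1980), 321--360.

\bibitem{OAI26} OpenAI, \emph{A modulus proof of Cannon's conjecture}, preprint, 2026, github.com/openai/math.

\bibitem{Ota90} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. \textbf{131} (1990), 151--162.

\end{thebibliography}

\end{document}
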